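\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddbar}{\partial\overline\partial}

\title{The Levi Problem for Algebraic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be the complement of an arbitrary curve $D$ in a smooth projective surface. We show that $U$ is Stein if and only if no connected component of $D$ can be contracted and $U$ contains neither a compact curve nor a compact Levi-flat hypersurface. We give equivalent criteria in terms of Levi currents and in terms of the infinitesimal neighborhoods of $D$. This solves Hartshorne's problem of characterizing the Stein algebraic surfaces. The main step is local: every compact curve of finite Ueda type in a complex surface, whatever its singularities, has strongly pseudoconcave neighborhoods.
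\end{abstract}

\noindent
{\bf Classification AMS 2020:} Primary: 32E40, 32Q28, 32U10; Secondary: 32J15, 14J99

\section{Introduction}

Let $X$ be a complex manifold of dimension $2$ and let $D\subset X$ be a compact curve with irreducible components $D_i$. The open set $U:=X\setminus D$ is locally Stein. When $X$ is projective, the Levi problem for $U$ amounts to deciding which smooth algebraic surfaces are Stein. Hartshorne raised this question \cite[Chap.~VI, \S3]{H} after Serre had found a Stein algebraic surface which is not affine. See also \cite{N,HP}.

Suppose that $D$ is connected. If the matrix $(D_i\cdot D_j)$ is negative definite, $D$ is \emph{exceptional}: it can be contracted to a normal point \cite{G2}. If the matrix has a positive eigenvalue, we call $D$ \emph{positive}. For $X$ projective, $U$ is then a proper modification of an affine variety \cite{Go,H}. In the remaining case we call $D$ \emph{null}. By Zariski's lemma, the kernel of the matrix is then spanned by a primitive effective divisor $Z$ with support $D$. The difficulty lies in the null case.

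The \emph{type} of a null curve is the supremum of the integers $k\ge1$ for which $D$ can be covered by open sets carrying local equations $w_j$ of $Z$ such that, near each point of $D$,
\begin{equation}\label{e:type}
w_j/w_l\equiv t_{jl}\pmod{w_l^k},\qquad t_{jl}\ \text{constant},\quad |t_{jl}|=1.
\end{equation}
The type is $0$ if there is no such $k$. We say that $D$ is \emph{flat} if one can achieve $|w_j|=|w_l|$. The function $u:=-\log|w_j|$ is then pluriharmonic in a deleted neighborhood of $D$, and its high level sets are compact real-analytic Levi-flat hypersurfaces. The basic result on null curves is the following.

\begin{theorem}[Ueda \cite{U1}]
Let $D$ be a smooth null curve. If its type is finite, $D$ has strongly pseudoconcave neighborhoods. If its type is infinite and its normal bundle is torsion or Diophantine, $D$ is flat.
\end{theorem}

The first assertion has been extended to some singular curves. Ueda \cite{U2} treated a rational curve with one node and type $0$. Koike \cite{K1} treated nodal curves whose dual graph is a cycle, in type $0$ and with a condition on higher order terms. He also treated nodal trees with trivial normal bundle, when the first obstruction is nonzero on every component. We prove the general statement.

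\begin{theorem}\label{T:local}
Let $D$ be a null curve of finite type in any complex surface. Then there are a neighborhood $V$ of $D$ and a smooth strictly psh function on $V\setminus D$ which tends to $+\infty$ along $D$.
\end{theorem}

No assumption is made on the singularities of $D$, on its dual graph, or on the multiplicities of $Z$. In the projective case this leads to a complete description of the ends of $U$.

\begin{theorem}\label{T:ends}
Let $D$ be a connected curve in a smooth projective surface. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] $D$ is exceptional.
\item[(b)] $D$ is positive, or null of finite type. Then $X\setminus D$ is a proper modification of a Stein space.
\item[(c)] $D$ is null of infinite type. Then $D$ is flat.
\end{enumerate}
\end{theorem}

Sibony \cite{S} proved that a manifold with a continuous psh exhaustion is Stein if and only if it carries no Levi current with compact support. These are the nonzero positive $\ddbar$-closed currents of bidimension $(1,1)$ with compact support. For algebraic surfaces we do not need to assume that an exhaustion exists.

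\begin{theorem}\label{T:main}
Let $D$ be a nonempty curve in a smooth projective surface $X$ and let $U=X\setminus D$. The following are equivalent.
\begin{enumerate}
\item[(i)] $U$ is Stein.
\item[(ii)] No connected component of $D$ is exceptional, and $U$ carries no Levi current with compact support.
\item[(iii)] No connected component of $D$ is exceptional, and $U$ contains no compact curve and no compact real-analytic Levi-flat hypersurface.
\item[(iv)] $U$ contains no compact curve, $D$ is connected, and $D$ is either positive or null of finite type.
\end{enumerate}
\end{theorem}

Theorem \ref{T:local} is the main contribution of the paper. As in \cite{U1}, we correct $w^{-n}$ by harmonic terms and take the square of the modulus. For a singular curve the correction does not exist on $D$ itself. We construct it on the nearby curves $\{w=\mathrm{const}\}$, in which each node is replaced by a cylinder of length $s=-\log|w|$. It turns out to depend rationally on $s$. The obstruction produces a total Levi curvature which may be as small as $1/s$, but the errors are only of size $1/s^2$. It remains to spread this curvature over the whole curve.

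Part (c) of Theorem \ref{T:ends} is global, since non-flat curves of infinite type exist in non-compact surfaces \cite{U1}. Ueda's linearization theorem is extended to singular curves in \cite{K1,X}. The arithmetic condition is removed for certain anticanonical curves in \cite{K2}, and for smooth elliptic curves in compact surfaces by Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ}. We include a proof of the form that the classification requires.

In Section \ref{S:nodal} we set up coordinates near a nodal curve. In Section \ref{S:psh} we prove Theorem \ref{T:local}. Section \ref{S:flat} deals with curves of infinite type. In Section \ref{S:stein} we prove Theorems \ref{T:ends} and \ref{T:main} and give examples.

\section{Neighborhoods of semistable curves}\label{S:nodal}

We call a null curve \emph{semistable} if its singular points are nodes, there is at least one of them, and $Z=D$. In this section $D$ is semistable. Let $\widetilde D$ be its normalization. A \emph{branch} $\beta$ is a point of $\widetilde D$ above a node, and $\beta'$ is the other branch at that node.

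The bundle $N:=\Oc(D)|_D$ has degree $0$ on each component of $\widetilde D$, so we can fix a flat metric on each component. At a node $p$, choose coordinates $(x,y)$ with $D=\{xy=0\}$ and put $\sigma_p:=xy$. After multiplying $x$ by a unit, we can assume that the frame $\sigma_p$ of $N^{-1}$ has constant norm $e^{-\kappa_\beta}$ on each branch $\beta$ at $p$.

View $(\kappa_\beta)$ as a $1$-cochain on the graph whose vertices are the nodes and the components, and whose edges are the branches. Rescaling the metrics and the $\sigma_p$ adds an arbitrary coboundary. So we can make the cochain harmonic:
\begin{equation}\label{e:kirch}
\kappa_\beta+\kappa_{\beta'}=0,\qquad \sum_{\beta\in\widetilde D_i}\kappa_\beta=0.
\end{equation}
Condition \eqref{e:type} with $k=1$ says that $N$ has a continuous metric which is flat on each component. Hence the type is $0$ if and only if $\kappa\neq0$.

After a common rescaling, the coordinates are defined on disjoint bidiscs $\{|x|,|y|<2\}$. Write $x_\beta$ for the coordinate ($x$ or $y$) along $\beta$. Put
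\[
C_p:=D\cap\{|x|,|y|<1\},\qquad A_\beta:=\{\tfrac14<|x_\beta|<1\}\subset C_p,
\]
and let $D^\circ$ be the complement in $D$ of the sets $\{|x|,|y|\le\frac14\}$. Then $D^\circ$ and the $C_p$ form a Stein cover of $D$, whose overlaps are the annuli $A_\beta$. Fix smooth cut-off functions $\chi_p$ supported in $\{|x|,|y|<\frac23\}$ and equal to $1$ on $\{|x|,|y|\le\frac13\}$.

By the tubular neighborhood theorem for Stein submanifolds \cite{Siu}, a neighborhood of $\overline{D^\circ}$ is isomorphic to a neighborhood of the zero section of the normal bundle. This gives a holomorphic projection $z$ onto $D$ and a multivalued local equation $\sigma_0$, the fiber coordinate in flat unit frames. Near each $A_\beta$ we fix the determination for which
\begin{equation}\label{e:sigma}
\sigma_0=e^{\kappa_\beta}\sigma_p\,(1+O(\sigma_p)).
\end{equation}
A multivalued function near $D^\circ$ has \emph{weight} $k$ if it has the same monodromy as $\sigma_0^k$. Gluing such functions to ordinary functions near the $C_p$, by means of the fixed determinations, defines a unitary flat line bundle $E_k$ near $D$. The index $j$ will stand for $0$ or for a node $p$.

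Assume $\kappa=0$. A \emph{system of order $n$} consists of local equations $w_0$ of weight $1$ near $D^\circ$ and $w_p$ near $C_p$, with $w_j=\sigma_j(1+O(\sigma_j))$ and
\[
w_0=w_p\,(1+O(w_p^n))\quad\text{near each }A_\beta.
\]
Then $w_0^{-n}-w_p^{-n}$ is holomorphic near $A_\beta$. Its restrictions to the annuli define the Ueda class $u_n\in H^1(D,E_{-n})$. The next lemma is standard, see \cite{U1,K1}.

\begin{lemma}\label{L:ueda}
If the type is at least $n\ge1$, there is a system of order $n$. For any such system, $u_n=0$ if and only if the type is larger than $n$.
\end{lemma}

\begin{proof}
The $\sigma_j$ form a system of order $1$. Suppose that a system of order $n$ has $u_n=0$, so that $w_0^{-n}-w_p^{-n}=a_0-a_p$ on the annuli. Extend the $a_j$ holomorphically. Then the functions $w_j(1-a_jw_j^n)^{-1/n}$ form a system of order $n+1$.

Conversely, let $(w'_j)$ satisfy \eqref{e:type} with $k=n+1$, on a finer cover to which we restrict our system. By the maximum principle, a holomorphic section of a unitary flat bundle on $D$ is flat. We apply this to $(w'_j/w_j)|_D$. After multiplication by constants we get $w'_j=w_j(1+b_jw_j^k)$ with $k=1$ and $b_j$ holomorphic.

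If $k<n$, the $b_j|_D$ form a section of $E_{-k}$, so they are constants $b_j^0$. Replacing $w'_j$ by $w'_j(1-b^0_jw_j'^{\,k})$ preserves \eqref{e:type} and raises $k$. When $k=n$, we have $w_j'^{\,-n}=w_j^{-n}-nb_j+O(w_j)$, so $u_n$ is a coboundary. The lemma follows by induction on $n$.
\end{proof}

\section{Strictly psh exhaustion functions}\label{S:psh}

We deduce Theorem \ref{T:local} from the following proposition.

\begin{proposition}\label{P:semistable}
Let $D$ be semistable of finite type $n$, and let $\sigma$ be the canonical section of $\Oc(D)$. There is a smooth strictly psh function $\Phi$ on a deleted neighborhood of $D$ such that $\Phi\asymp|\sigma|^{-2n}$ if $n\ge1$, and $\Phi\asymp(\log|\sigma|)^4$ if $n=0$.
\end{proposition}

If $n\geq1$, fix a system $(w_j)$ of order $n$. If $n=0$, put $w_j=\sigma_j$. Replacing $x$ by $xw_p/\sigma_p$, which does not change $x$ on $D$, we can assume that $w_p=xy$. Put $s_j:=-\log|w_j|$.

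Let $V$ be a small neighborhood of $D$. The \emph{neck} at $p$ is the part of $V\setminus D$ where $|x|,|y|\le\frac23$. Its \emph{ends} are the two pieces where $\max(|x|,|y|)\geq\frac13$. Its \emph{middle third} is the piece where $|x|,|y|\le e^{-s_p/3}$. The complement of the necks in $V\setminus D$ is the \emph{body}.

On a neck we set $w=w_p$, $\tau=\log x$ and $\varpi=|x|+|y|+1/s_p$. On the body we set $w=w_0$ and $\varpi=1$, and $\tau$ is one of finitely many local coordinates of $D^\circ$, composed with $z$. In both cases
\[
\zeta:=\log w,\qquad s:=-\log|w|.
\]
Derivatives and $\mathcal C^2$ norms refer to the coordinates $(\tau,\zeta)$. We write $\Lc F$ for the Levi form of $F$ at the vector $\xi=\xi_1\partial_\tau+\xi_2\partial_\zeta$. All estimates are for large $s$, and $c,C$ denote positive constants.

We say that a function depends \emph{rationally} on $s$ if it is a finite sum $\sum r_\nu(s)h_\nu$, where the $h_\nu$ do not depend on $s$ and the $r_\nu$ are rational and bounded at infinity. Note that $r_\nu'=O(s^{-2})$ and $r_\nu''=O(s^{-3})$. A harmonic function on $A_\beta$ has \emph{no flux} if its Fourier expansion has no term in $\log|x_\beta|$. Harmonic functions may be complex valued.

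\begin{lemma}\label{L:laplace}
Fix a weight $k$. For each $\beta$, let $e_\beta$ be a harmonic function with no flux on $A_\beta$, depending rationally on $s$. For large $s$ there are a harmonic function $h$ of weight $k$ on $D^\circ$, harmonic functions $H_\beta$ on the unit disc with $H_\beta(0)=0$, and numbers $b_\beta$, all depending rationally on $s$, such that
\begin{equation}\label{e:laplace}
h+e_\beta=H_\beta+b_\beta+m_\beta\log|x_\beta|\quad\text{on }A_\beta,\qquad m_\beta=\frac{b_\beta-b_{\beta'}}{s}.
\end{equation}
\end{lemma}

\begin{proof}
By linearity we can assume that $e_\beta$ does not depend on $s$. Let $B$ be the set of branches. Let $\mathcal K\subset\C^B$ be the space of values at the branches of the flat sections of $E_k$ over $\widetilde D$.

For $m\in\C^B$, we look for $h$ in the form $h'-\sum_\beta\chi_p\,(e_\beta-m_\beta\log|x_\beta|)$, with $h'$ a smooth section over $\widetilde D$ which is harmonic where $|x_\beta|<\frac13$. The harmonicity of $h$ becomes a Poisson equation for $h'$ on $\widetilde D$, with right-hand side supported in the annuli. Since $e_\beta$ has no flux, the integral of the right-hand side over $A_\beta$ is a fixed multiple of $m_\beta$. So the equation is solvable if and only if $m\perp\mathcal K$. The first identity in \eqref{e:laplace} then holds with $b_\beta=h'(\beta)$. Thus
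\[
b=b^0+\Gamma m+q,
\]
where $b^0$ is fixed, $\Gamma$ is linear and $q\in\mathcal K$ is arbitrary.

Let $\Pi$ be the orthogonal projection onto the space $\{m:\ m_{\beta'}=-m_\beta\}$. It remains to solve $sm=2\Pi b$. The image of $\Pi$ is the orthogonal sum of $\Pi\mathcal K$ and $\mathcal M:=\mathcal K^\perp\cap\operatorname{Im}\Pi$. Let $\Pi'$ be the orthogonal projection onto $\mathcal M$. For large $s$, the equation $sm=2\Pi'(b^0+\Gamma m)$ has a unique solution $m\in\mathcal M$, which is rational in $s$ and is $O(1/s)$. Finally choose $q$, as an affine function of $m$, so that $\Pi q=(\Pi'-\Pi)(b^0+\Gamma m)$.
\end{proof}

To a solution of \eqref{e:laplace} we attach the function $h(z;s_0)$ near $D^\circ$ and, at a node with $x=x_\beta$, the function
\begin{equation}\label{e:neck}
h_p:=H_\beta(x)+H_{\beta'}(y)+b_\beta+m_\beta\log|x|,\qquad\text{with }s=s_p.
\end{equation}
The last formula is symmetric in the two branches, because $b_\beta+m_\beta\log|x|=b_{\beta'}+m_{\beta'}\log|y|$ when $\log|xy|=-s$. Both functions are harmonic along the curves $w=\mathrm{const}$.

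The next lemma will move curvature from a region $\Omega$ to the rest of $V\setminus D$.

\begin{lemma}\label{L:spread}
Let $\Omega$ be either a set $z^{-1}(\Delta)$ in the body, where $\Delta$ is a small disc, or the middle third of a neck. There is a smooth real function $G=O(s)$ on $V\setminus D$, with bounded first and second derivatives, such that $G_{\tau\bar\tau}\ge\varpi$ outside $\Omega$. In the second case we can also have $G_{\tau\bar\tau}\ge-C/s$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $H$ be the fiber of $z$ over the center of $\Delta$ in the first case, and the disc $\{x=y\}$ in the second. Then $H\cdot D>0$. The image of the intersection matrix is the hyperplane $\{\sum d_i=0\}$. So there are integers $a>0$ and $a_i$ such that $A:=aH+\sum a_iD_i$ has positive degree on every component of $D$.

Since $\Oc(A)|_D$ is ample, $\Oc(A)$ has a smooth metric whose curvature is positive on $\widetilde D$. Let $G_1$ be minus the logarithm of the norm of the canonical meromorphic section. Off $H$, we have $(G_1)_{\tau\bar\tau}\ge c$ on the body. On a neck $\partial_\tau=x\partial_x-y\partial_y$, so
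\[
(G_1)_{\tau\bar\tau}\ge c(|x|^2+|y|^2)-C|w|.
\]

We remove the singularity along $H$. In the first case, replace the logarithmic pole by a smooth function of $z$ inside $\Delta$. In the second case, choose a smooth function $\theta$ on $[0,1]$ with $\theta(t)=\min(t,1-t)$ outside $(\frac13,\frac23)$, and put $M:=-s\,\theta(-\log|x|/s)$. Outside $\Omega$ we have $M=\max(\log|x|,\log|y|)$, and on $\Omega$ we have $M_{\tau\bar\tau}=O(1/s)$. Add $a\chi_p(\log|x-y|-M)$ to $G_1$. This term cancels the pole and is $O(|w|)$ in $\mathcal C^2$ on the ends. In both cases call the resulting function $G_2$.

On each neck, the function
\[
\rho_p:=|x|+|y|-\frac{\log|x|\,\log|y|}{s}
\]
satisfies $(\rho_p)_{\tau\bar\tau}\ge\varpi/4$, and it is bounded in $\mathcal C^2$ on the ends. We take $G:=K G_2+5\sum_p\chi_p\rho_p$ with $K$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:semistable}]
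{\it Step 1: correction of $w^{-n}$ for $n\ge1$.} We construct functions
\[
\phi_0=\sum_{k+l\le n}w_0^k\bar w_0^l\,h^{kl}(z;s_0),\qquad
\phi_p=\sum_{k+l\le n}w_p^k\bar w_p^l\,h_p^{kl},
\]
where $h^{kl}$ has weight $-n-k+l$, and $h^{kl}$, $h_p^{kl}$ come from Lemma \ref{L:laplace}. Near $A_\beta$, use the coordinates $x=x_\beta$ and $w=w_p$. Treat $s$ as a parameter, so that $h_p^{kl}$ is given by \eqref{e:neck} with $y=w/x$. Consider
\[
\Delta_\beta:=w_0^{-n}-w^{-n}+\sum_{k+l\le n}w^k\bar w^l\,\big(h^{kl}(z;s)-h_p^{kl}\big).
\]
For fixed $s$, each function $h^{kl}(z;s)-h_p^{kl}$ is pluriharmonic near $A_\beta$, also across $w=0$. Its Taylor expansion in $w,\bar w$ consists of a constant term and of positive powers of $w$ and $\bar w$. The coefficients of these powers are holomorphic or antiholomorphic on $A_\beta$, hence have no flux. The function $w_0^{-n}-w^{-n}$ is holomorphic.

So the coefficient of $w^k\bar w^l$ in $\Delta_\beta$ is
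\[
h^{kl}-H^{kl}_\beta-b^{kl}_\beta-m^{kl}_\beta\log|x|+e^{kl}_\beta,
\]
where $e_\beta^{kl}$ is harmonic, has no flux, is rational in $s$, and involves only terms of lower total degree. By induction on $k+l$, Lemma \ref{L:laplace} makes all these coefficients vanish. Then $\Delta_\beta=O(|w|^{n+1})$ in $\mathcal C^2$ on the ends, with $s=s_p$.

The true difference $\delta:=(w_0^{-n}+\phi_0)-(w_p^{-n}+\phi_p)$ is obtained from $\Delta_\beta$ by using $w_0,s_0$ instead of $w,s$ in the terms of $\phi_0$. We have $\log(w_0/w)=O(w^n)$. So this changes the terms with $k+l\ge1$ by $O(|w|^{n+1})$. It changes $h^{00}$ by $O(s^{-2}|w|^n)$, because $r_\nu'=O(s^{-2})$. Therefore
\begin{equation}\label{e:delta}
\delta=O(s^{-2}|w|^n)\quad\text{in $\mathcal C^2$ on the ends.}
\end{equation}
Put $\phi:=\phi_0$ on the body and $\phi:=\phi_p+(1-\chi_p)\delta$ on the necks. Then $f:=w^{-n}+\phi$ is a smooth section of $E_{-n}$ on $V\setminus D$.

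The function $\phi$ and its first derivatives are bounded, and
\begin{equation}\label{e:phi}
\begin{gathered}
|\phi_\tau|+|\phi_{\bar\tau}|\le C\varpi,\qquad |\phi_{\tau\bar\tau}|\le Cs^{-2}\varpi|w|^n,\\
|\phi_{\tau\bar\zeta}|+|\phi_{\zeta\bar\tau}|+|\phi_{\zeta\bar\zeta}|\le Cs^{-2}.
\end{gathered}
\end{equation}
The first estimate follows from \eqref{e:neck} and $m_\beta=O(1/s)$. The second follows from \eqref{e:delta}, since $\phi_0$ and $\phi_p$ are harmonic in $\tau$. For the third, the terms with $k+l\ge1$ are $O(|w|)$ in $\mathcal C^2$. The leading term is a combination of pluriharmonic functions with coefficients $r_\nu(s)$, so each of its mixed derivatives contains a factor $r_\nu'$ or $r_\nu''$. The only unbounded one of these pluriharmonic functions is $\log|x|=O(s)$, and its coefficient satisfies $m_\beta''=O(s^{-3})$.

We now use $u_n\neq0$. The data $e^{00}_\beta$ are holomorphic and represent $u_n$. Let $h^\infty,H_\beta^\infty,b^\infty_\beta$ be the limits as $s\to\infty$ of the corresponding solution. Then $h^\infty+e^{00}_\beta=H_\beta^\infty+b_\beta^\infty$. If $h^\infty$ were holomorphic and $b^\infty_\beta=b^\infty_{\beta'}$ at every node, $u_n$ would be zero. So one of the following holds.
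\begin{enumerate}
\item[(I)] $h^\infty$ is not holomorphic. Then $|\phi_{\bar\tau}|^2\ge c$ on a set $\Omega=z^{-1}(\Delta)$ in the body.
\item[(II)] $b^\infty_\beta\ne b^\infty_{\beta'}$ at some node. On the middle third $\Omega$ of that neck we have $\phi_{\bar\tau}=m^{00}_\beta/2+O(e^{-s/3})$, hence $|\phi_{\bar\tau}|^2\ge cs^{-2}$.
\end{enumerate}

Put $F:=|f|^2$, $R:=|w|^{-n}$ and $\mu:=\partial f(\xi)=\xi_1\phi_\tau+\xi_2(-nw^{-n}+\phi_\zeta)$. Then
\begin{equation}\label{e:xi}
R|\xi_2|\le C(|\mu|+\varpi|\xi_1|),
\end{equation}
and
\[
\Lc F=|\mu|^2+|\bar\xi_1\phi_{\bar\tau}+\bar\xi_2\phi_{\bar\zeta}|^2+2\operatorname{Re}(\bar f\,\Lc\phi).
\]
By \eqref{e:phi} and \eqref{e:xi}, the last term is at most
\[
Cs^{-2}\big(\varpi|\xi_1|^2+R|\xi_1||\xi_2|+R|\xi_2|^2\big)\le\tfrac12|\mu|^2+Cs^{-2}\varpi|\xi_1|^2
\]
in absolute value. Here we used $\varpi\ge1/s$. The second term is at least $\frac12|\phi_{\bar\tau}|^2|\xi_1|^2-C|\xi_2|^2$. Since $|\xi_2|^2\le CR^{-2}(|\mu|^2+|\xi_1|^2)$, we obtain
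\begin{equation}\label{e:levi}
\Lc F\ge c|\xi_2|^2+\big(\gamma-Cs^{-2}\varpi\big)|\xi_1|^2,
\end{equation}
with $\gamma=\frac12|\phi_{\bar\tau}|^2$. We also put $v:=\frac1n\log|f|$, which is $s+O(|w|)$ in $\mathcal C^2$.

\medskip
{\it Step 2: the case $n=0$.} By \eqref{e:kirch}, there is a real harmonic function $\ell$ on $\widetilde D\setminus B$ with $\ell=-4\kappa_\beta\log|x_\beta|+O(1)$ at each branch. Put
\[
F_0:=s_0^2+\ell(z),\qquad F_p:=s_p^2+2\kappa_\beta(\log|y|-\log|x|),\quad\text{where }x=x_\beta.
\]
By \eqref{e:kirch}, $F_p$ does not depend on the choice of the branch. On the end along $\beta$ we have $F_p=s^2-2\kappa_\beta s-4\kappa_\beta\log|x|$, and $s_0=s-\kappa_\beta+O(|w|)$ by \eqref{e:sigma}. Hence $F_0-F_p=e_\beta(x)+O(s|w|)$, where $e_\beta$ is real and harmonic with no flux.

Apply Lemma \ref{L:laplace} in weight $0$ and take real parts. Put $\phi_0:=h(z;s_0)$ and $\phi_p:=h_p$. Since $s_0-s_p$ is bounded, $\delta:=(F_0+\phi_0)-(F_p+\phi_p)$ is $O(s^{-2})$ in $\mathcal C^2$ on the ends. Define $\phi$ as in Step 1. It satisfies \eqref{e:phi} with $n=0$.

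The function $F:=F_j+\phi$ is well defined on $V\setminus D$, and $F=s^2+O(s)$. Since $F_j-s^2$ is pluriharmonic and $\Lc(s^2)=\frac12|\xi_2|^2$, inequality \eqref{e:levi} holds with $\gamma=0$. Let $\Omega$ be the middle third of a neck with $\kappa_\beta\ne0$. There we have
\begin{equation}\label{e:grad}
F_\tau=-2\kappa_\beta+o(1),\qquad F_\zeta=O(s).
\end{equation}
In this case we put $v:=\sqrt F$.

\medskip
{\it Step 3: conclusion.} In all cases $v=s+O(1)$, $v_\tau=O(s^{-1})$ and $v_{\tau\bar\tau}=O(s^{-3})$. The other first derivatives and mixed second derivatives of $v$ are bounded. Let $G$ be given by Lemma \ref{L:spread} for $\Omega$, and put $g:=G/v^2$. Then $g=O(1/s)$, its first derivatives and mixed second derivatives are $O(s^{-2})$, and
\[
g_{\tau\bar\tau}=v^{-2}G_{\tau\bar\tau}+O(s^{-4}).
\]
For a constant $K$, put $\Psi:=F+Kg$. From \eqref{e:levi} we get
\begin{equation}\label{e:final}
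\Lc\Psi\ge\tfrac c2|\xi_2|^2+\big(\gamma-Cs^{-2}\varpi+Kv^{-2}G_{\tau\bar\tau}-C_Ks^{-4}\big)|\xi_1|^2,
\end{equation}
where $C$ does not depend on $K$. Fix $K>2C$. Since $s^{-4}=o(s^{-2}\varpi)$, the form \eqref{e:final} is positive definite outside $\Omega$ for large $s$.

On $\Omega$, in case (I), we have $\gamma\ge c$ and the other terms in the bracket are $O(s^{-2})$. In case (II), we have $\gamma\ge cs^{-2}$ and the other terms are at least $-C'_Ks^{-3}$, because $\varpi=O(1/s)$ on $\Omega$. So for $n\ge1$ the function $\Phi:=\Psi$ is strictly psh near $D$.

For $n=0$, take $\Phi:=\Psi^2$, so that $\Lc\Phi=2\Psi\,(\Lc\Psi+|\partial\Psi(\xi)|^2/\Psi)$. By \eqref{e:grad}, on $\Omega$ we have
\[
|\partial\Psi(\xi)|^2/\Psi\ge c's^{-2}|\xi_1|^2-C'|\xi_2|^2.
\]
The left-hand side is nonnegative, so it dominates $\epsilon$ times the right-hand side for every $\epsilon\in(0,1]$. For small $\epsilon$, we conclude as in case (II).
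\end{proof}

We now pass to arbitrary curves. Condition \eqref{e:type} makes sense for any multiple of $Z$. By taking powers or local roots, we see that $Z$ has infinite type if and only if its multiples do. Infinite type is also preserved by pull-back. The next lemma gives a converse.

\begin{lemma}\label{L:descent}
Let $\pi:V'\to V$ be a proper surjective generically finite map of connected complex surfaces. Assume that $R^1\pi_*\Oc=0$ and that the connected components of the fibers are simply connected. If $\pi^*Z$ has infinite type, so has $Z$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ be local equations of $Z$. Consider on $D$ the sheaf $\mathcal Q:=\Oc/(\Oc(-kZ)\oplus i\R)$, and let $\mathcal Q'$ be the analogous sheaf for $\pi^*Z$ on $\pi^{-1}(D)$. Condition \eqref{e:type} holds if and only if the cocycle $\log(\sigma_j/\sigma_l)$ is zero in $H^1(D,\mathcal Q)$.

The bundle $\Oc(-k\pi^*Z)$ is trivial near each fiber. So the hypotheses give $R^1\pi_*(\Oc(-k\pi^*Z)\oplus i\R)=0$, and $\pi_*\Oc\to\pi_*\mathcal Q'$ is onto. The trace, divided by $\deg\pi$, therefore induces a left inverse of $\mathcal Q\to\pi_*\mathcal Q'$. Hence both maps
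\[
H^1(D,\mathcal Q)\to H^1(D,\pi_*\mathcal Q')\to H^1(\pi^{-1}(D),\mathcal Q')
\]
are injective, the second one by the Leray spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
Blow up points of $D$ until the total transform has simple normal crossings and at least one node. By Lemma \ref{L:descent} its type is still finite. So we can assume that $D$ has this form. Write $Z=\sum m_iD_i$ and let $m$ be a common multiple of the $m_i$.

On a neighborhood $V$ which retracts onto $D$, the bundle $\Oc(Z)$ is topologically trivial, so it has an $m$-th root. Form the cyclic cover $t^m=\sigma$, where $\sigma$ is the canonical section of $\Oc(Z)$. Normalize it and take the minimal resolution $\pi:V'\to V$. This is the usual semistable reduction \cite[III.10]{BHPV}. The singular points of the normalization have the form $x'y'=t^k$, and $\pi^*Z=mD'$ with $D'$ reduced and nodal.

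After shrinking $V$ and keeping one component of $V'$, we can assume that $D'$ is connected, hence semistable. The singularities $x'y'=t^k$ are rational, so Lemma \ref{L:descent} applies and $D'$ has finite type. Let $\Phi$ be given by Proposition \ref{P:semistable}. The map $\pi$ is a finite unramified cover over $V\setminus D$. The sum of $\Phi$ over the fibers of $\pi$ is the required function.
\end{proof}

\section{An obstruction to Steinness: flat curves}\label{S:flat}

In this section $D$ is a semistable curve in a compact K\"ahler surface $X$. We fix a neighborhood $V$ which retracts by deformation onto $D$.

\begin{proposition}\label{P:flat}
If $D$ has infinite type, it is flat.
\end{proposition}

We use a majorant series, as in \cite{U1}. The small divisors are avoided by solving $\dbar$ on $X$ rather than on $D$. The treatment of bundles which extend to $X$ is close to arguments of Neeman \cite{N}. The reduction to antiholomorphic forms in Lemma \ref{L:uniform} is familiar from the work of Green and Lazarsfeld \cite{GL}.

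\begin{lemma}\label{L:form}
Suppose that a nonzero holomorphic $1$-form on $X$, with values in a unitary flat line bundle $L$, vanishes on $\widetilde D$. Then $D$ is flat.
\end{lemma}

\begin{proof}
The form is closed. Its local primitives which vanish on $D$ glue to a section $g\not\equiv0$ of $L$ near $D$. Write $\operatorname{div}g=A+A'$, where $A$ has support $D$ and $A'$ has no component in $D$. Since $L$ is flat and $A\cdot D=0$, we get $A'\cdot D=0$. So $A'$ does not meet $D$. Then $A\cdot D_i=0$ for all $i$, and $A=kD$. The local roots $g^{1/k}$ are the required equations.
\end{proof}

\begin{lemma}\label{L:uniform}
Assume that $D$ is not flat. There is a constant $K$ with the following property. Let $E$ be a unitary flat line bundle on $V$ which is not the restriction of one on $X$. Let $\psi$ be a smooth $\dbar$-closed $E$-valued $(0,1)$-form with compact support in $V$. Let $F$ be a continuous section of $E|_D$, smooth on $\widetilde D$, with $\dbar F=\psi$ on $\widetilde D$. Then $\sup_D|F|\le K\sup_V|\psi|$.
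\end{lemma}

\begin{proof}
All norms are sup norms. Let $\mathcal A$ be the space of real harmonic $1$-forms on $X$. If $\alpha\in\mathcal A$ is exact on $D$, then $\alpha^{1,0}$ vanishes on $\widetilde D$. So $\mathcal A$ injects in $H^1(D,\R)$ by Lemma \ref{L:form}. Choose a space $\mathcal B$ of bounded closed real $1$-forms on $V$ such that $\mathcal A\oplus\mathcal B\simeq H^1(D,\R)$. Since $H_1(D,\mathbb Z)$ is free, every $E$ is the trivial bundle with a connection $d+i\eta$, where $\eta$ lies in a fixed bounded subset of $\mathcal A\oplus\mathcal B$.

Fix a point $o\in D$. For $u$ continuous on $D$ and smooth on $\widetilde D$, with $u(o)=0$, and for $\eta\in\mathcal A\oplus\mathcal B$, we have
\begin{equation}\label{e:closed}
\|u\|+\|\eta\|\le C\,\|\dbar u+i\eta^{0,1}\|_{\widetilde D}.
\end{equation}
Otherwise, since a bound on $u$ and $\dbar u$ gives a H\"older bound, we would find a pair $(u,\eta)\ne0$ with $\dbar u+i\eta^{0,1}=0$. Then $e^u$ is a holomorphic section for $d+i\eta$, hence a flat one. So $\eta$ is exact on $D$, which forces $\eta=0$ and $u=0$.

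Suppose the lemma fails along a sequence with $\|F\|=1$ and $\|\psi\|\to0$. We omit the index. A subsequence of the $F$ converges uniformly to a nonzero holomorphic section of a limit bundle, which is therefore trivial. After a unitary change of gauge, we can assume that $\eta\to0$ and $F\to1$. Write $\eta=\alpha+\beta$ with $\alpha\in\mathcal A$ and $\beta\in\mathcal B$. We have $\beta\ne0$, since $E$ does not extend to $X$. Put $\epsilon':=i\alpha^{0,1}$ and $\epsilon'':=i\beta^{0,1}$. Extending $\psi$ by zero, we have on $X$
\[
\dbar\psi+\epsilon'\wedge\psi=-\epsilon''\wedge\psi.
\]

Let $T$ be the composition of the Green operator of $X$ with $\dbar^*$. It is bounded for the sup norm and kills harmonic forms. As $\epsilon'$ is small, the equation $h+T(\epsilon'h)=T\psi$ has a smooth solution with $\|h\|\le C\|\psi\|$. The form $\psi':=\psi-\dbar h-\epsilon'h$ satisfies $T\psi'=0$. So $\psi'=\gamma+e$, with $\gamma$ harmonic and $e=T\dbar\psi'$. Moreover
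\[
\dbar\psi'=-\epsilon''\wedge\psi-\epsilon'\wedge\gamma-\epsilon'\wedge e.
\]
The form $\epsilon'\wedge\gamma$ is antiholomorphic, hence harmonic. Applying $T$, we get $\|e\|\le C\|\beta\|\,\|\psi\|$.

On $\widetilde D$ we now have $(\dbar+\epsilon'+\epsilon'')(F-h)=\gamma+e-\epsilon''h$. Write $F-h=a(1+u)$, with $a$ constant and $u(o)=0$. Then $a\to1$ and $u\to0$. The harmonic form $\epsilon'-\gamma/a$ equals $i\alpha_1^{0,1}$ for some $\alpha_1\in\mathcal A$. Thus
\[
\dbar u+i(\alpha_1+\beta)^{0,1}=-(\epsilon'+\epsilon'')u+(e-\epsilon''h)/a=o(\|u\|)+o(\|\beta\|).
\]
Since $\|\alpha_1+\beta\|\ge c\|\beta\|>0$, this contradicts \eqref{e:closed}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:flat}]
Assume that $D$ is not flat. We look for $w_j$ as the solution of
\begin{equation}\label{e:funct}
\sigma_j=S_j(w_j),\qquad S_j(w):=w\exp\Big(\sum_{k\ge1}a_{j,k}w^k\Big).
\end{equation}
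Here $a_{0,k}$ is a holomorphic function of $z\in D^\circ$ of weight $-k$, and $a_{p,k}$ is holomorphic on the bidisc $\{|x|,|y|<1\}$. Write $[w^n]$ for the coefficient of $w^n$. At each point, Lagrange's inversion formula gives
\begin{equation}\label{e:lagrange}
\tfrac1nw_j^{-n}=P_j+a_{j,n}+O(\sigma_j),\qquad P_j:=\sum_{k=1}^n\frac{[w^n]S_j^k}{k\,\sigma_j^k}.
\end{equation}
The Faber polynomial $P_j$ involves only the $a_{j,k}$ with $k<n$.

Suppose that these coefficients have been chosen, are bounded, and define a system of order $n$. Then $g:=P_0-P_p$ is holomorphic near the annuli and represents $u_n/n$. By Lemma \ref{L:ueda}, we can write $g=a_{p,n}-a_{0,n}$ on the annuli. Extend $a=a_{p,n}$ from $C_p$ to the bidisc by $a(x,0)+a(0,y)-a(0,0)$. By \eqref{e:lagrange}, we obtain a system of order $n+1$.

We estimate the new coefficients. Fix a small $\delta>0$ and put
\[
\alpha_k:=\max_j\sup|a_{j,k}|,\quad S(w):=w\exp\Big(\sum\alpha_kw^k\Big),\quad M_n:=-[w^n]\log(1-S/\delta).
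\]
The number $M_n$ depends only on $\alpha_1,\dots,\alpha_{n-1}$, and $|P_j|\le M_n$ wherever $|\sigma_j|\ge\delta$. We apply the maximum principle to $g$ on the discs $\{z=\mathrm{const},\,|\sigma_0|\le2\delta\}$ over $\frac14<|x_\beta|\le\frac12$, and on the discs $\{x_\beta=\mathrm{const},\,|\sigma_p|\le2\delta\}$ over $\frac13\le|x_\beta|<1$. These discs lie in both charts. Hence $|g|\le2M_n$ on them, and in particular on all of $A_\beta$.

Put $\chi_0:=1-\sum\chi_p$. Fix a cut-off function $\theta$ with support in a thin neighborhood of $D$, equal to $1$ where $|\sigma_j|\le2\delta$. Define the sections of $E_{-n}$
\[
\Theta:=\theta\sum_j\chi_jP_j,\qquad F:=\sum_j\chi_ja_{j,n}|_D.
\]
Near $D$ we have $\dbar\Theta=-g\sum\dbar\chi_p$. So $\dbar\Theta$ extends to a smooth closed form $\psi$ with compact support in $V$. It satisfies $|\psi|\le CM_n$, with $C$ independent of $n$, and $\psi=-\dbar F$ on $\widetilde D$.

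We claim that $E_{-n}$ is not the restriction of a unitary flat bundle $L$ on $X$. Otherwise, write $\psi=\dbar h+\gamma$ on $X$, with $\gamma$ harmonic and $L$-valued. On $\widetilde D$ the form $\gamma$ is antiholomorphic and $\dbar$-exact, so it vanishes. Lemma \ref{L:form}, applied to $\bar\gamma$, gives $\gamma=0$. Then $\Theta-h$ is a meromorphic section of $L$ whose divisor near $D$ is $-nD$. The local roots $(\Theta-h)^{-1/n}$ show that $D$ is flat, contrary to our assumption.

So Lemma \ref{L:uniform} gives $|F|\le CM_n$. On $D$ we have $a_{0,n}=F-\sum\chi_pg$ and $a_{p,n}=F+\chi_0g$. Therefore $\alpha_n\le KM_n$, with $K$ independent of $n$. By induction, $S$ is majorized by the solution $S^*$ of
\[
S^*=w\,(1-S^*/\delta)^{-K},
\]
which converges by the implicit function theorem. So \eqref{e:funct} defines holomorphic local equations $w_j$. They agree to infinite order along the annuli, hence near them. Thus $D$ is flat, a contradiction.
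\end{proof}

\section{Stein algebraic surfaces}\label{S:stein}

We use the theorem of Grauert \cite{G1,G2}: a manifold with an exhaustion function which is strictly psh outside a compact set is a proper modification of a Stein space, and it is Stein if it contains no compact analytic set of positive dimension.

\begin{proof}[Proof of Theorem \ref{T:ends}]
The positive case was recalled in the introduction. The case of finite type follows from Theorem \ref{T:local} and Grauert's theorem.

Assume that the type is infinite. After blowing up points of $D$, we can assume that $Z=\sum m_iD_i$ has simple normal crossings and at least one node. Let $m$ be a common multiple of the $m_i$. By Kawamata's covering lemma \cite[Prop.~4.1.12]{L}, there is a finite cover $\pi:X'\to X$, with $X'$ smooth and projective, such that $\pi^*D_i=(m/m_i)D_i'$ and $D':=\sum D'_i$ is reduced with simple normal crossings. Then $\pi^*Z=mD'$. Each connected component of $D'$ is semistable of infinite type, hence flat by Proposition \ref{P:flat}.

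Let $u'=-\log|w'_j|$ be the corresponding function near $D'$. Let $u$ be $m/\deg\pi$ times the sum of $u'$ over the fibers of $\pi$, counted with multiplicity. On a deleted neighborhood of $D$, the function $u$ is continuous, and it is pluriharmonic off the branch curve. So it is pluriharmonic. For a local equation $\sigma$ of $Z$, the function $u+\log|\sigma|$ is locally bounded, so it extends pluriharmonically across $D$. This holds on the original surface as well. Hence $u=-\log|w_j|$ for suitable local equations $w_j$ of $Z$, and $D$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that $U$ is Stein. Holomorphic functions near an exceptional curve extend across it, so no component of $D$ is exceptional. A strictly psh function on $U$ excludes compact curves and compact Levi-flat hypersurfaces, by the maximum principle. It excludes Levi currents with compact support, by integration by parts. So (i) implies (ii) and (iii).

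Assume (ii) or (iii). Then $U$ contains no compact curve. If a connected component of $D$ were flat, then for large $t$ the set $\{u=t\}$ would be a compact real-analytic Levi-flat hypersurface in $U$. It would carry the nonzero positive closed current $i\ddbar\max(u,t)$. So by Theorem \ref{T:ends}, every connected component of $D$ is in case (b). Hence $U$ has an exhaustion which is strictly psh outside a compact set, and $U$ is Stein. A Stein surface has one end, so $D$ is connected. This proves (i) and (iv).

Finally, (iv) implies (i) by Theorem \ref{T:ends}(b).
\end{proof}

\begin{corollary}
Let $D$ be a curve in a smooth projective surface $X$. Then $X\setminus D$ has a smooth psh exhaustion function if and only if no connected component of $D$ is exceptional.
\end{corollary}

\begin{proof}
A psh function is bounded above near a contracted curve, since it extends across a normal point. Near any other connected component, Theorem \ref{T:ends} gives a smooth psh function tending to $+\infty$. Compose these functions with a convex increasing function which vanishes on a large half-line, and extend by zero.
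\end{proof}

\begin{example}
Let $C$ be any irreducible singular plane curve of degree $d\ge3$. Blow up $d^2$ smooth points of $C$, and let $D\subset X$ be the strict transform. Then $D$ is null, so $X\setminus D$ is not an affine variety.

The group $\operatorname{Pic}^0(D)$ is not compact, and the unitary flat bundles form a compact subgroup. The map which sends the $d^2$ points to $\Oc(D)|_D$ is dominant. So $D$ has type $0$ for almost every choice of the points. A curve disjoint from $D$ would give a nontrivial relation in $\operatorname{Pic}(C)$ between the points and the class of a line, and there is none for very general points. By Theorem \ref{T:main}, $X\setminus D$ is Stein for almost every choice. For a nodal cubic this is due to Ueda \cite{U2}.
\end{example}

\begin{thebibliography}{CFSTZ}

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\it Compact complex surfaces}, 2nd ed., Springer, 2004.

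\bibitem[CFSTZ]{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti, J. Zhang, Compact K\"ahler surfaces with semipositive anticanonical bundle, arXiv:2609.26716.

\bibitem[Go]{Go} J. E. Goodman, Affine open subsets of algebraic varieties and ample divisors, {\it Ann. of Math.} 89 (1969), 160--183.

\bibitem[G1]{G1} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, {\it Ann. of Math.} 68 (1958), 460--472.

\bibitem[G2]{G2} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, {\it Math. Ann.} 146 (1962), 331--368.

\bibitem[GL]{GL} M. Green, R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, {\it Invent. Math.} 90 (1987), 389--407.

\bibitem[H]{H} R. Hartshorne, {\it Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[HP]{HP} A. H\"oring, T. Peternell, Stein complements in compact K\"ahler manifolds, arXiv:2111.03303.

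\bibitem[K1]{K1} T. Koike, Ueda theory for compact curves with nodes, {\it Indiana Univ. Math. J.} 66 (2017), 845--876.

\bibitem[K2]{K2} T. Koike, Hermitian metrics on the anti-canonical bundle of the blow-up of the projective plane at nine points, arXiv:1909.06827.

\bibitem[L]{L} R. Lazarsfeld, {\it Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[N]{N} A. Neeman, Ueda theory: theorems and problems, {\it Mem. Amer. Math. Soc.} 81 (1989), no. 415.

\bibitem[S]{S} N. Sibony, Levi problem in complex manifolds, {\it Math. Ann.} 371 (2018), 1047--1067.

\bibitem[Siu]{Siu} Y.-T. Siu, Every Stein subvariety admits a Stein neighborhood, {\it Invent. Math.} 38 (1976), 89--100.

\bibitem[U1]{U1} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, {\it J. Math. Kyoto Univ.} 22 (1983), 583--607.

\bibitem[U2]{U2} T. Ueda, Neighborhood of a rational curve with a node, {\it Publ. Res. Inst. Math. Sci.} 27 (1991), 681--693.

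\bibitem[UL]{X} Ueda-type linearization for singular curves, preprint, arXiv:2612.09133.

\end{thebibliography}

\end{document}
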